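\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{xcolor}
\usepackage{mdframed}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}:}

\title{A Tight Degree Lower Bound for\\ Distributed Maximal Independent Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A maximal independent set (MIS) of an $n$-node graph of maximum degree $\Delta$
can be computed in $O(\log\Delta)+\poly(\log\log n)$ distributed rounds
[Ghaffari, SODA'16; Rozho\v{n} and Ghaffari, STOC'20]. The term $\log\Delta$ was
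known to be necessary only for $\Delta\le 2^{O(\sqrt{\log n})}$. We prove that it
is necessary up to $\Delta=n^{1/\log\log n}$: every randomized algorithm needs
\[
\Omega\big(\min\{\log\Delta,\ \log n/\log\log n\}\big)
\]
rounds. This determines the \emph{global complexity} of MIS, up to a constant
factor, whenever $(\log\log n)^4\le\log\Delta\le\log n/\log\log n$.

\smallskip
The same construction determines the \emph{local complexity}, the time until any
given node has decided with probability $1-\eps$. For all $1/\Delta\le\eps\le1/4$
it is $\Theta\big(\log\Delta\,/\log(2+\frac{\log\Delta}{\log(1/\eps)})\big)$.

\smallskip
The hard graph is explicit, and the proof uses only counting and symmetry.
Both lower bounds therefore hold for quantum algorithms as well.
\end{abstract}

\section{Introduction and Related Work}

The algorithms of Luby~\cite{Luby} and of Alon, Babai and Itai~\cite{ABI} compute
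a Maximal Independent Set (MIS) in $O(\log n)$ rounds. Building on Barenboim,
Elkin, Pettie and Schneider~\cite{BEPS}, Ghaffari~\cite{Gha} replaced $\log n$ by
$\log\Delta$, at the price of an additive term that has since become
$\poly(\log\log n)$~\cite{RG,GHMN}. He singled out the range
$\log\Delta=\omega(\sqrt{\log n})$ as the main remaining gap. We close this gap for
all $\log\Delta\le\log n/\log\log n$, by showing that his algorithm is optimal
there.

We use the $\mathsf{LOCAL}$ model. The nodes of an $n$-node graph have distinct
identifiers from $\{1,\dots,n\}$. They know $n$, a bound $\Delta$ on the degrees,
and the identifiers of their neighbors. In each synchronous round they may send
arbitrary messages to their neighbors. At some point a node \emph{decides},
irrevocably, whether it is in the MIS. An algorithm is \emph{sound} if the
decisions made so far always agree with some MIS. Logarithms are to base $2$.

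\subsection{Local Complexity}

The analysis in~\cite{Gha} is organized around a question about single nodes.

\begin{mdframed}[backgroundcolor=gray!10]
\textbf{Local Complexity Question}: What is the least $r$ for which some sound
algorithm, on every graph of maximum degree at most $\Delta$, leaves each node
undecided after $r$ rounds with probability at most $\eps$?
\end{mdframed}

The answer given there is $O(\log\Delta+\log1/\eps)$. Bar-Yehuda, Censor-Hillel,
Ghaffari and Schwartzman~\cite{BCGS} improved it to $O(\log\Delta/\log\log\Delta)$
for large $\eps$. For constant $\eps$ this matches the bound of Kuhn, Moscibroda
and Wattenhofer~\cite{KMW}, as adapted in~\cite{BGKO}. The opposite end,
$\eps=1/\poly(\Delta)$, is addressed by the survival bound of Khoury and
Schild~\cite{KS25}. We determine the whole curve.

\begin{theorem}\label{thm:local}
For all sufficiently large $\Delta$ and all $1/\Delta\le\eps\le1/4$, the local
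complexity of MIS is
\[
\Theta\left(\frac{\log\Delta}{\log\big(2+\frac{\log\Delta}{\log(1/\eps)}\big)}\right).
\]
The lower bound holds on graphs with $\Delta^{O(\log\log\Delta)}$ nodes, and with
$\Delta^{O(1)}$ nodes if $\eps$ is constant.
\end{theorem}

The upper bound is the algorithm of~\cite{BCGS} with a suitable parameter; see
Appendix~\ref{app:upper}. Our contribution is the lower bound. The size of its
graphs is what matters for global complexity: the $\Omega(\log\Delta)$ argument
of~\cite{KS25} needs $\Delta^{\Theta(\log\Delta)}$ nodes.

\subsection{Global Complexity}

Now consider the time until all nodes have decided. Kuhn et al.~\cite{KMW} proved
a lower bound of $\Omega(\min\{\log\Delta/\log\log\Delta,\sqrt{\log n/\log\log n}\})$.
Khoury and Schild~\cite{KS25} raised it to $\Omega(\min\{\log\Delta,\sqrt{\log n}\})$.
Both arguments use graphs that look like trees, or line graphs of trees, up to the
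relevant radius, and this confines them to $\sqrt{\log n}$.

Very recently, Khoury and Schild~\cite{KS26} passed this barrier and proved
$\Omega(\log n/\log\log n)$. They replace the vertices of a high-girth graph of
degree $D$ by cliques of size at least $e^D$, and its edges by random bipartite
graphs. Their bound is $\Omega(D/\log D)$, which in terms of the degree is
$\Omega(\log\Delta/\log\log\Delta)$.

It thus remained possible that $\log\Delta$ could be beaten once
$\log\Delta\gg\sqrt{\log n}$. For approximate matching and vertex cover, the optimal
dependence on $\Delta$ does improve at large degrees, as Davies-Peck
showed~\cite{DP}. Our main result rules this out for MIS up to
$\Delta=n^{1/\log\log n}$.

\begin{theorem}\label{thm:global}
Suppose that $\mu=\min\{\log\Delta,\ \log n/\log\log n\}$ exceeds an absolute
constant. For every randomized algorithm that stops within $\mu/3000$ rounds, there
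is an $n$-node graph of maximum degree at most $\Delta$ on which it outputs an MIS
with probability at most $1/\mu$.
\end{theorem}

This improves the known bounds whenever $\omega(\sqrt{\log n})\le\log\Delta\le
o(\log n)$. As a function of $n$ alone it equals the bound of~\cite{KS26}. We do
not decide whether MIS can be solved in $o(\log n)$ rounds on all graphs.

From~\cite{KS26} we take the plan of blowing up a high-girth skeleton of small
degree, and from~\cite{KMW} the plan of surrounding the relevant nodes by layers of
indistinguishable decoys. What is new is an algebraic way to build the decoys, and
a variable-length encoding under which each round of delay costs only a constant
factor in the degree.

\subsection{Other Implications}

\begin{enumerate}
\item[(C1)] The upper bound $O(\log\Delta)+\widetilde O(\log^3\log n)$
of~\cite{Gha,RG}, as proved in~\cite[Theorem 7]{GHMN}, is optimal for
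$(\log\log n)^4\le\log\Delta\le\log n/\log\log n$. No algorithm runs in
$o(\log\Delta)+o(\log n/\log\log n)$ rounds. In particular, the $o(\log\Delta)$
dependence obtained in~\cite{KSgirth} for girth at least $7$ cannot be extended to
general graphs even with such a large additive term.

\item[(C2)] A \emph{weak MIS} is an independent set that dominates each node with
probability $1-1/\poly(\Delta)$. It is a subroutine in the Lov\'asz Local Lemma
algorithm of Chung, Pettie and Su~\cite{CPS}, and can be computed in $O(\log\Delta)$
rounds~\cite{Gha}. One more round turns it into sound decisions. So by
Theorem~\ref{thm:local}, this time is optimal already on graphs with
$\Delta^{O(\log\log\Delta)}$ nodes.

\item[(C3)] We use only one property of algorithms, the no-signaling property
stated before Lemma~\ref{lem:guess}. Quantum algorithms have it, even with shared
entanglement~\cite{GKM}. Hence there is no asymptotic quantum advantage for MIS in
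the range of (C1). The best published quantum lower bound we know of is that of Kuhn
et al., transferred in~\cite{BCC}; see also~\cite[Problem 2]{KS26}.
\end{enumerate}

\section{Warm Up: Hiding an Independent Set Behind Shared Secrets}

This section is motivation only; the proofs do not depend on it. The nodes of our
graph are grouped into \emph{clusters}, and each node represents a guess about some
hidden values. We want every MIS to contain a correct guess in most clusters,
although correct and incorrect guesses look alike up to a large radius.

\subsection{Hiding: Take 1}

Index a set of clusters by $\F_2^\ell$, and call this set a \emph{line}. Share a
secret bit $\beta$ along the line as in Shamir's scheme~\cite{Shamir}: cluster $u$
gets the share $s+\beta u$, for a random $s\in\F_2^\ell$. One share says nothing
about $\beta$, and two shares determine it. A node of cluster $u$ is a guess for the
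share of $u$ together with a guess for $\beta$. Join two nodes of different clusters
if their guessed shares are consistent and imply that both guessed bits are wrong.

It is convenient to name a node by its errors, $x_0$ in the share and $x_1$ in the
bit. Nodes $(x_0,x_1)$ in $u$ and $(x_0',x_1')$ in $u'$ are then adjacent exactly
when
\begin{equation}\label{eq:gadget}
x_1=x_1'\qquad\text{and}\qquad x_0+x_0'=(1+x_1)(u+u').
\end{equation}
This rule has two useful features. First, \emph{new errors are rare}: an independent
set contains the node $(0,1)$ in at most one cluster of the line. Second,
\emph{errors do little harm}: a node with $x_0\ne0$ is adjacent to the correct node
$(0,0)$ in at most one other cluster, namely $u+x_0$.

\subsection{Hiding: Take 2}

Now use $T$ levels, and let the shares of level $t$ protect the bits of level $t+1$,
each bit on its own line. A node guesses the values of all levels, except level $0$,
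which is known. Each round of communication reveals one more level.

At any one level, an independent set can spoil the correct guess in only a
$\poly(\ell)\,2^{-\ell}$ fraction of the clusters. With $\ell=\Theta(\log T)$, most
correct guesses survive all levels, so every MIS contains them, and finding them
takes about $T$ rounds. But a node now carries $\Theta(T\log T)$ bits, so this only
gives $T=\Theta(\log\Delta/\log\log\Delta)$.

We cannot simply take $\ell=O(1)$, because a constant number of levels could then
spoil every cluster. The obstacle is inherent: by Appendix~\ref{app:upper}, any fixed
node can be decided with constant probability in $O(\log\Delta/\log\log\Delta)$
rounds. The surviving node must therefore depend on the independent set.

\section{The New Graph and Its Local Complexity}

\paragraph{The Intuition}
We offer each level in several \emph{strengths}. Strength $i$ costs $\Theta(i)$ bits
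and is spoiled in a $2^{-\Theta(i)}$ fraction of the clusters. A node chooses a
\emph{route}, that is, one strength for each level. A typical cluster has an
unspoiled route that is weak almost everywhere and strong only around the levels
where it has to be. Such a route costs $O(1)$ bits per level on average.

For this to work, the edges of a level must join nodes regardless of their earlier
routes. Otherwise each route would have its own supply of errors, and an independent
set could aim them at the few routes that remain unspoiled. But then an error made
at one strength is invisible to nodes that used another strength, and such errors
accumulate. We control them with a \emph{floor}: a sequence of strengths that every
node must guess in addition to its route. A route can climb only along the floor,
and the floor reaches strength $i$ every $O(2^i)$ levels. An invisible error of
strength $i$ therefore lasts for only $O(2^i)$ levels.

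\paragraph{The Floor and the Routes}
Fix integers $k\ge10$ and $h\ge1$, and put
\[
T=2^{h+1}-1,\qquad J=k+h,\qquad q=2^{10J}.
\]
The \emph{levels} are $0,1,\dots,T$. Let $S_0=(0)$, and let $S_r$ consist of two
copies of $S_{r-1}$ followed by the entry $r$. Thus $S_2=(0,0,1,0,0,1,2)$. (These are
the exponents in the restart schedule of Luby, Sinclair and Zuckerman~\cite{LSZ}.)
The sequence $S_h$ has length $T$. Define the \emph{floor} by $m(0)=J$ and
$m(t)=k+S_h(t)$ for $1\le t\le T$. It has three properties.
\begin{enumerate}[label=(M\arabic*),noitemsep]
\item $m(0)=m(T)=J$, $\ k\le m(t)\le J$, and $m(t+1)\le m(t)+1$.
\item For $k\le i\le J$, any interval of levels on which $m<i$ has fewer than
$2^{i-k+1}$ levels.
\item $\sum_{t=1}^T m(t)\le(k+1)T$.
\end{enumerate}
Property (M1) follows by induction. For (M2), put $r=i-k$. Then $S_h$ is a
concatenation of entries larger than $r$ and of copies of $S_r$, each of which has
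length $2^{r+1}-1$ and ends in $r$. For (M3), the entries of $S_h$ sum to
$2^{h+1}-h-2\le T$.

A \emph{route} is a sequence of integers $j(0),\dots,j(T)$ with $m(t)\le j(t)\le J$
such that:
\begin{enumerate}[label=(R\arabic*),noitemsep]
\item if $j(t+1)>m(t+1)$, then $j(t)\ge j(t+1)$;
\item $\sum_{t:\,j(t)>m(t)}j(t)\le T/4^k$.
\end{enumerate}
By (M1) and (R1), every route has $j(0)=j(T)=J$ and $j(t+1)\le j(t)+1$.

A \emph{slot} is a pair $(t,i)$ with $0\le t\le T$ and $m(t)\le i\le J$. It holds a
vector from $V_i=\F_2^{10i}$, whose $c$-th bit we denote by $[c]$. We regard $V_i$ as
an additive subgroup of the field $\F_q$, so that $V_J=\F_q$.

\paragraph{The Skeleton}
A \emph{type} is a tuple $\theta=(t,i,i',c)$, where $(t,i)$ and $(t+1,i')$ are slots,
$i'\le i+1$, and $1\le c\le10i'$. Its purpose is to let slot $(t,i)$ protect bit $c$
of slot $(t+1,i')$. At most $10(i+1)^2$ types begin with a given $(t,i)$. So there are
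at most $10TJ(J+1)^2\le q$ types, and we can give them distinct labels
$p_\theta\in\F_q$.

Following the idea of Margulis~\cite{Margulis}, we obtain high girth from unipotent
matrices. For $\theta=(t,i,i',c)$ and $w\in V_i$, define over the ring
$\F_q[z]/(z^{2T})$
\[
g_\theta(w)=\Id+zwN_\theta,\qquad
N_\theta=\begin{pmatrix}1\\p_\theta\end{pmatrix}\begin{pmatrix}p_\theta&1\end{pmatrix}.
\]
In characteristic $2$ we have $N_\theta^2=0$, and so
$g_\theta(w)g_\theta(w')=g_\theta(w+w')$. Let $X$ be the group generated by all these
matrices; then $|X|\le q^{8T}$. We call its elements \emph{clusters}. For each type
$\theta$, the \emph{$\theta$-lines} $\{v\,g_\theta(w):w\in V_i\}$ partition $X$ into
sets of size $2^{10i}$. The \emph{skeleton} is the graph on $X$ in which two clusters
are adjacent if they share a line.

\begin{mdframed}[backgroundcolor=gray!20]
\textbf{The Graph $G_{k,h}$}: A node is a triple $(v,j,x)$. Here $v$ is a cluster,
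$j$ is a route, and $x$ assigns a vector to each of the slots $(t,m(t))$ and
$(t,j(t))$ for $0\le t\le T$, subject to $x(0,J)=0$. Write
\[
\bar x_t=x(t,m(t)),\qquad x_t=x(t,j(t)).
\]
If $j(t)=m(t)$, these two are the same entry. Nodes $(v,j,x)$ and $(v',j',x')$ are
\emph{$t$-aligned} if $j(t)=j'(t)$ and $\bar x_s=\bar x'_s$ for all $s<t$. They are
adjacent in the following two cases.
\begin{enumerate}[label=(E\arabic*)]
\item $v=v'$, and for some $t$ they are $t$-aligned and $x_t\ne x'_t$.
\item $v'=v\,g_\theta(w)$ for some $\theta=(t,i,i',c)$ and $w\ne0$; they are
$t$-aligned; $j(t)=i$ and $j(t+1)=j'(t+1)=i'$; and for some $b\in\F_2$,
\[
x_{t+1}[c]=x'_{t+1}[c]=b\qquad\text{and}\qquad x_t+x'_t=(1+b)\,w .
\]
\end{enumerate}
\end{mdframed}

Rule (E2) is the rule~\eqref{eq:gadget} of the warm up. It is symmetric because
$g_\theta(w)$ is an involution. As there, $x$ records errors, so the correct guesses
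are the \emph{zero nodes} $(v,j,0)$. The triples are only our names for the nodes;
algorithms see identifiers.

\paragraph{The Analysis}
We prove the following statement, and derive Theorem~\ref{thm:local} from it at the
end of the section.

\begin{theorem}\label{thm:core}
The graph $G_{k,h}$ has maximum degree at most $2^{32kT}$ and at most $2^{92JT}$
nodes. For every sound algorithm, there are an assignment of identifiers and a node
that is undecided after $T-2$ rounds with probability at least $2^{-1-2T/2^k}$.
\end{theorem}

\begin{lemma}\label{lem:size}
There are at most $2^{2T/2^k}$ routes, and the bounds on degree and size in
Theorem~\ref{thm:core} hold.
\end{lemma}
\begin{proof}
Let $B=\lfloor T/4^k\rfloor$. A route is determined by the $T$ nonnegative integers
$j(t)-m(t)$, $1\le t\le T$, and their sum is at most $B$. By the binomial theorem,
the number of routes is therefore at most
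\[
\binom{T+B}{B}\le2^{kB}(1+2^{-k})^{T+B}\le2^{0.5\,T/2^k}\cdot2^{1.5\,T/2^k}.
\]
Given the route, $x$ has at most $10(k+1)T+10T/4^k$ free bits, by (M3) and (R2). So a
cluster has at most $2^{12kT}$ nodes. Each cluster has at most $q(q-1)$ skeleton
neighbors, and $J\le kT$. Hence the maximum degree is at most
$q^22^{12kT}\le2^{32kT}$. The number of nodes is at most
$q^{8T}2^{12kT}\le2^{92JT}$.
\end{proof}

The next three lemmas show that no independent set can dominate all the zero nodes of
a typical cluster. Fix an independent set $I$. Call a node \emph{$t$-clean} if
$\bar x_s=0$ for all $s<t$. A cluster is \emph{$(t,i)$-faulty} if it contains a
$t$-clean node of $I$ with $j(t)=i$ and $x_t\ne0$.

\begin{lemma}\label{lem:faulty}
For each slot $(t,i)$, at most a $2^{-8i}$ fraction of the clusters are
$(t,i)$-faulty.
\end{lemma}
\begin{proof}
For $t\ge1$, call a cluster \emph{newly $(t,i)$-faulty} if it contains a $t$-clean
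node of $I$ with $j(t)=i$, $x_t\ne0$ and $x_{t-1}=0$. We first bound these clusters.
Such a node has $j(t-1)=i_0$ for some $i_0\ge i-1$, and $x_t[c]=1$ for some
$c\le10i$. Fix $i_0$ and $c$, and let $\theta=(t-1,i_0,i,c)$. Two such nodes in
different clusters of a $\theta$-line are $(t-1)$-aligned and satisfy (E2) with $b=1$.
Since $I$ is independent, at most one cluster per $\theta$-line contains one. So the
fraction of newly $(t,i)$-faulty clusters is at most
\begin{equation}\label{eq:new}
10i\sum_{i_0\ge i-1}2^{-10i_0}\le20i\cdot2^{10-10i}.
\end{equation}

Now let $(u,j,x)\in I$ witness that $u$ is $(t,i)$-faulty. Let $\tau$ be the least
level such that $x_\tau,\dots,x_t$ are all nonzero. Then $\tau\ge1$, because $x_0=0$.
So $u$ is newly $(\tau,i')$-faulty, where $i'=j(\tau)$.

For $\tau\le s<t$ we have $\bar x_s=0\ne x_s$, and therefore $j(s)>m(s)$. This implies
$j(s+1)\le j(s)$. Indeed, if $j(s+1)>m(s+1)$ this is (R1), and otherwise
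$j(s+1)=m(s+1)\le m(s)+1\le j(s)$. Hence $i'\ge i$, and $m(s)<j(s)\le i'$ for all
$\tau\le s<t$. By (M2), $t-\tau<2^{i'-k+1}$.

Thus each $i'\ge i$ leaves at most $2^{i'-k+1}$ possibilities for $\tau$. By
\eqref{eq:new} and $i\ge k\ge10$, the fraction of $(t,i)$-faulty clusters is at most
\[
\sum_{i'\ge i}2^{i'-k+1}\cdot20i'\cdot2^{10-10i'}
\le\sum_{i'\ge i}40i'\,2^{-9i'}\le80i\,2^{-9i}\le2^{-8i}.\qedhere
\]
\end{proof}

Any two $t$-clean nodes with $j(t)=i$ are $t$-aligned. By (E1), all such nodes of $I$
in one cluster have the same $x_t$. For a $(t,i)$-faulty cluster $u$, call this common
value $w(u,t,i)$. A cluster $v$ is \emph{$(t,i)$-blocked} if it is $(t,i)$-faulty, or
if $v=u\,g_\theta(w(u,t,i))$ for some $(t,i)$-faulty cluster $u$ and some type
$\theta$ beginning with $(t,i)$. No cluster is blocked at level $0$.

\begin{lemma}\label{lem:blocked}
For each slot $(t,i)$, at most a $2^{-6i}$ fraction of the clusters are
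$(t,i)$-blocked. If the zero node $(v,j,0)$ has a neighbor in $I$, then $v$ is
$(t,j(t))$-blocked for some $t$.
\end{lemma}
\begin{proof}
A $(t,i)$-faulty cluster accounts for at most $1+10(i+1)^2\le4^i$ blocked clusters.
So the first claim follows from Lemma~\ref{lem:faulty}.

Let $(u,j',x)\in I$ be adjacent to $(v,j,0)$ by a rule applied at level $t$. The two
nodes are $t$-aligned, so $(u,j',x)$ is $t$-clean and $j'(t)=j(t)$. In case (E1),
$u=v$ and $x_t\ne0$, so $v$ is $(t,j(t))$-faulty. In case (E2), $v=u\,g_\theta(w)$
with $w\ne0$. The zero node forces $b=0$, and hence $x_t=w$. So $u$ is
$(t,j(t))$-faulty with $w(u,t,j(t))=w$, and $v$ is $(t,j(t))$-blocked.
\end{proof}

\begin{lemma}\label{lem:spare}
At least $3/4$ of the clusters contain a zero node with no neighbor in $I$. In
particular, every MIS contains a zero node in at least $3/4$ of the clusters.
\end{lemma}
\begin{proof}
For a cluster $v$, let $W(v)$ be the sum of $(i+1)2^{i-k+2}$ over all slots $(s,i)$
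with $i<J$ for which $v$ is $(s,i)$-blocked. Each term is at most $2^{2i-8}$. By
Lemma~\ref{lem:blocked}, the average of $W$ is at most
$T\sum_{i\ge k}2^{-6i}2^{2i-8}\le T/16^k$. So $W(v)>T/4^k$ for at most a $4^{-k}$
fraction of the clusters. At most a $T2^{-6J}\le2^{-5J}$ fraction are $(t,J)$-blocked
for some $t$. These fractions sum to less than $1/4$. Let $v$ be any other cluster; we
construct an unblocked route for it.

Suppose $v$ is $(s,i)$-blocked, so that $m(s)\le i<J$. Let $\tau$ be the last level
before $s$ with $m(\tau)>i$. It exists because $m(0)=J$. Call $\{\tau+1,\dots,s\}$ a
\emph{detour of height $i+1$}. By (M2), it has fewer than $2^{i-k+2}$ levels. Let
$j(t)$ be the maximum of $m(t)$ and the heights of all detours containing $t$. Then
$m(t)\le j(t)\le J$.

To check (R1), suppose $j(t+1)>m(t+1)$. Then $t+1$ lies in a detour of height $j(t+1)$.
Either $t$ lies in the same detour, or $t$ is its level $\tau$. In both cases
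$j(t)\ge j(t+1)$. To check (R2), charge each level with $j(t)>m(t)$ to a detour of
height $j(t)$ that contains it. The total is at most $W(v)\le T/4^k$. So $j$ is a
route.

Finally, if $v$ is $(t,i)$-blocked, then $t$ lies in a detour of height $i+1$, and so
$j(t)>i$. Thus $v$ is never $(t,j(t))$-blocked. By Lemma~\ref{lem:blocked}, $(v,j,0)$
has no neighbor in $I$.
\end{proof}

It remains to show that zero nodes cannot be recognized quickly. A \emph{word} is a
sequence $\omega=(\theta_1,w_1)\cdots(\theta_L,w_L)$, and its value is
$g(\omega)=g_{\theta_1}(w_1)\cdots g_{\theta_L}(w_L)$. To \emph{reduce} a word,
repeatedly delete letters with $w=0$ and merge neighboring letters
$(\theta,w)(\theta,w')$ into $(\theta,w+w')$. This does not change its value.

\begin{lemma}\label{lem:girth}
A word of length at most $2T-1$ and value $\Id$ reduces to the empty word.
\end{lemma}
\begin{proof}
Otherwise it reduces to a word of length $L$, with $1\le L\le2T-1$, in which all $w_s$
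are nonzero and consecutive types differ. The coefficient of $z^L$ in its value is
\[
w_1\cdots w_L\,N_{\theta_1}\cdots N_{\theta_L}
=w_1\cdots w_L\prod_{s<L}(p_{\theta_s}+p_{\theta_{s+1}})
\begin{pmatrix}1\\p_{\theta_1}\end{pmatrix}\begin{pmatrix}p_{\theta_L}&1\end{pmatrix},
\]
which is nonzero. So the value is not $\Id$.
\end{proof}

\begin{lemma}\label{lem:symmetry}
Let $v$ be a cluster and $a\in\F_q$, and let $\mathcal B$ be the set of clusters within
skeleton distance $T-1$ of $v$. The subgraph of $G_{k,h}$ induced by the nodes in
$\mathcal B$ has an automorphism $\Phi$ that maps each cluster to itself. On cluster
$v$, it adds $a$ to $x_T$ and changes nothing else.
\end{lemma}
\begin{proof}
A \emph{shift} $\sigma$ assigns a vector to every slot. For $\theta=(t,i,i',c)$ and
$w\in V_i$, let $A_\theta(w)$ be the map on shifts that adds
$\sigma(t+1,i')[c]\cdot w$ to slot $(t,i)$ and leaves the other slots unchanged. Then
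$A_\theta(0)$ is the identity and $A_\theta(w)A_\theta(w')=A_\theta(w+w')$. For a word
$\omega$, let $A(\omega)$ apply the maps of its letters from left to right. Reducing
$\omega$ does not change $A(\omega)$. By Lemma~\ref{lem:girth}, $A(\omega)$ is the
identity whenever $\omega$ has length at most $2T-1$ and value $\Id$.

Let $\sigma_v$ be $a$ in slot $(T,J)$ and zero elsewhere. For $u=v\,g(\omega)$ with
$\omega$ of length at most $T-1$, put $\sigma_u=A(\omega)\sigma_v$. We claim that this
is well defined, and that
\begin{equation}\label{eq:shift}
\sigma_{u'}=A_\theta(w)\,\sigma_u\qquad
\text{whenever } u,u'\in\mathcal B\text{ and }u'=u\,g_\theta(w).
\end{equation}
Indeed, let $\omega$ and $\omega'$ be words of length at most $T-1$ leading to $u$ and
$u'$. Consider $\omega$, followed by $(\theta,w)$, followed by the reverse of
$\omega'$. All letters are involutions, both as matrices and as maps. So this word has
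value $\Id$ and length at most $2T-1$, and hence
$A(\omega')=A_\theta(w)A(\omega)$. Taking $w=0$ shows that $\sigma_u$ is well defined,
and the general case gives~\eqref{eq:shift}.

Each letter lowers the least level on which a shift is nonzero by at most one. So every
$\sigma_u$ vanishes on level $0$. We may therefore define
$\Phi(u,j,x)=(u,j,x+\sigma_u)$, where $\sigma_u$ is restricted to the slots of $x$.
Since $\Phi$ is an involution, it suffices to check that it maps edges to edges.

Rule (E1) only compares entries of two nodes in the same slots, and both nodes receive
the same shift. So these edges are preserved. Now take an edge given by (E2) between
$u$ and $u'=u\,g_\theta(w)$, and let $\beta=\sigma_u(t+1,i')[c]$. By~\eqref{eq:shift},
$\sigma_u$ and $\sigma_{u'}$ agree except in slot $(t,i)$, where they differ by
$\beta w$. So the images are still $t$-aligned. Their common bit becomes $b+\beta$, and
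the sum $x_t+x'_t$ becomes $(1+b)w+\beta w=(1+(b+\beta))w$. Hence the images satisfy
(E2).
\end{proof}

We use the following \emph{no-signaling} property. Let $S$ be a set of identifiers.
Suppose two $n$-node inputs have the same subgraph, with the same identifiers, on the
nodes within distance $r+1$ of $S$. Then the decisions that $S$ makes in the first $r$
rounds have the same joint distribution on both inputs.

\begin{lemma}\label{lem:guess}
Run any algorithm for $T-2$ rounds on $G_{k,h}$, possibly padded with isolated nodes,
with a uniformly random assignment of identifiers. Let $I_v$ be the set of nodes of
cluster $v$ that have decided to be in the MIS. The probability that $I_v$ is
independent and contains a zero node is at most $1/q$.
\end{lemma}
\begin{proof}
For $a\in\F_q$, let $F(a)$ be the event that $I_v$ is independent and contains a
$T$-clean node with $x_T=a$. The event in the lemma implies $F(0)$. Any two $T$-clean
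nodes are $T$-aligned, so the $q$ events $F(a)$ are disjoint by (E1). It suffices to
show that they are equally likely.

Take $\Phi$ from Lemma~\ref{lem:symmetry} and extend it by the identity outside
$\mathcal B$. Let $\iota$ be an assignment of identifiers. The assignments $\iota$ and
$\iota\circ\Phi$ give cluster $v$ the same set $S$ of identifiers. They also give the
same labeled subgraph within distance $T-1$ of $S$, because paths of that length from
cluster $v$ stay in $\mathcal B$. By no-signaling, $\Phi(I_v)$ under $\iota\circ\Phi$
is distributed as $I_v$ under $\iota$. If $\iota$ is uniform, then so is
$\iota\circ\Phi$. Hence $I_v$ and $\Phi(I_v)$ have the same distribution. Finally,
$I_v$ satisfies $F(0)$ exactly when $\Phi(I_v)$ satisfies $F(a)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
The degree and size are bounded in Lemma~\ref{lem:size}. Run a sound algorithm for
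$T-2$ rounds with random identifiers. Its decisions agree with some MIS. By
Lemma~\ref{lem:spare}, this MIS contains a zero node in at least $3/4$ of the clusters.
Each of these nodes is either undecided or has decided to be in the MIS. By
Lemma~\ref{lem:guess}, the second case occurs in an expected fraction at most $1/q$ of
the clusters. So the expected number of undecided zero nodes is at least
$(3/4-1/q)|X|\ge|X|/2$.

By Lemma~\ref{lem:size}, there are at most $2^{2T/2^k}|X|$ zero nodes. One of them is
therefore undecided with probability at least $2^{-1-2T/2^k}$. By averaging, the same
holds for some fixed assignment of identifiers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $D=\log\Delta$ and $\lambda=\log(1/\eps)$, so that $2\le\lambda\le D$. Put
$k=10+\lceil\log(D/\lambda)\rceil$. Choose the largest $h$ with $T=2^{h+1}-1\le D/(32k)$.
As $k\le11+\log D$, for large $\Delta$ we have $h\ge1$ and
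\[
T-2=\Omega(D/k)=\Omega\big(D/\log(2+D/\lambda)\big).
\]
The graph $G_{k,h}$ has maximum degree at most $2^{32kT}\le\Delta$. Moreover,
$2T/2^k<\lambda/2\le\lambda-1$. By Theorem~\ref{thm:core}, some node is undecided after
$T-2$ rounds with probability greater than $2^{-\lambda}=\eps$.

Since $h\le\log D$, the graph has at most $2^{92(k+h)T}=\Delta^{O(1+(\log D)/k)}$ nodes.
This is always $\Delta^{O(\log\log\Delta)}$, and it is $\Delta^{O(1)}$ for constant
$\eps$.

For the upper bound, apply Lemma~\ref{lem:upper} with $K=4(D/\lambda)^{1/3}$. Both
$D/\log K$ and $K^2\lambda=16D/(D/\lambda)^{1/3}$ are $O(D/\log(2+D/\lambda))$.
\end{proof}

\section{Improved Global Lower Bound}

For global complexity it does not matter which zero node is missed, so we can take the
smallest value of $k$. The degree is then $2^{O(T)}$ and the size is $2^{O(T\log T)}$.

\begin{proof}[Proof of Theorem~\ref{thm:global}]
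Let $k=10$, and choose the largest $h$ with $T=2^{h+1}-1\le\mu/1000$. Then
$2T+1>\mu/1000$. For large $\mu$ we thus have $h\ge1$ and $T-2\ge\mu/3000$.

By Lemma~\ref{lem:size}, $G_{10,h}$ has maximum degree at most $2^{320T}\le\Delta$.
Also $J\le10+\log T\le2\log\log n$, so it has at most
$2^{184\,T\log\log n}\le n$ nodes. Add isolated nodes to get exactly $n$ nodes, and
assign the identifiers uniformly at random.

Suppose an algorithm stops within $T-2$ rounds and outputs an MIS with probability
$\pi$. Whenever it does, Lemma~\ref{lem:spare} shows that the event of
Lemma~\ref{lem:guess} occurs in at least $3/4$ of the clusters. By
Lemma~\ref{lem:guess}, the expected fraction of such clusters is at most $1/q$. Hence
$\pi\le4/(3q)$. Since $q\ge2^{99}T\ge2\mu$, we get $\pi\le1/\mu$. By averaging, the same
bound holds for some fixed assignment of identifiers.
\end{proof}

\section{Concluding Remarks}

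We showed that MIS needs $\Omega(\log\Delta)$ rounds for all $\Delta\le n^{1/\log\log n}$,
and we determined its local complexity for all $\eps\ge1/\Delta$.

The main open question is the range $\Delta>n^{1/\log\log n}$. At $\Delta=n^{\Theta(1)}$
the complexity lies between $\log n/\log\log n$ and $\log n$. In our graph the clusters
have only $2^{O(T)}$ nodes, so the whole loss is in the skeleton, which has degree
$\poly(T)$ and girth $\Theta(T)$. Lowering its degree cannot remove the loss. Nodes that
know their clusters can color a skeleton of degree $d$ and process the color classes in
turn, in $O(d+\log^*n)$ rounds. A proof of $\Omega(\log n)$ along these lines would thus
need a skeleton with many short cycles. A second question is maximal matching, to which
our construction does not apply.

\appendix
\section{The Matching Upper Bound, due to Bar-Yehuda et al.}\label{app:upper}

Bar-Yehuda et al.~\cite{BCGS} run the algorithm of~\cite{Gha} with a step factor $K$ in
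place of $2$. We need every value of $K$, so we include a version of their analysis.

\begin{lemma}\label{lem:upper}
For all $K\ge4$, $\Delta\ge2$ and $\eps\le1/2$, there is a sound algorithm in which each
node decides within $O(\log\Delta/\log K+K^2\log(1/\eps))$ rounds with probability at
least $1-\eps$.
\end{lemma}
\begin{proof}
Each undecided node $v$ keeps a probability $p_t(v)$, initially $1/K$. Let $d_t(v)$ be
the sum of these probabilities over its undecided neighbors. In iteration $t$, node $v$
is marked with probability $p_t(v)$. A marked node with no marked neighbor joins the MIS,
and its neighbors decide against joining. Then $p_{t+1}(v)=p_t(v)/K$ if $d_t(v)\ge2$, and
$p_{t+1}(v)=\min\{Kp_t(v),1/K\}$ otherwise. The algorithm is sound, and an iteration takes
$O(1)$ rounds.

Fix $v$ and write $d_t=d_t(v)$. Let $s_t$ be the sum of $p_t(u)$ over the undecided
neighbors $u$ with $d_t(u)<2$. Call iteration $t$ \emph{golden} if $p_t(v)=1/K$ and
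$d_t<2$, or if $s_t\ge K^{-2}$. Recall that $1-p\ge4^{-p}$ for $p\le1/2$. In the first
case, $v$ joins with probability at least $1/(16K)$. In the second, expose the marks of
the neighbors counted in $s_t$ one at a time until a marked one appears. This happens with
probability at least $1-e^{-1/K^2}\ge1/(2K^2)$, and that neighbor then joins with
conditional probability at least $1/16$. So every golden iteration decides $v$ with
probability at least $1/(32K^2)$, whatever the history.

Suppose $v$ survives $r$ iterations. Let $g$ of them be golden, and let $b$ of them be
non-golden with $d_t\ge2$. Put $f_t=\max\{d_t,2/K\}$ and $L=\log_K\Delta$. Always
$f_{t+1}\le Kf_t$. In a non-golden iteration,
\[
d_{t+1}\le Ks_t+d_t/K\le(1+d_t)/K .
\]
Hence $f_{t+1}\le f_t$ in such an iteration, and $f_{t+1}\le2f_t/K\le f_t/\sqrt K$ if
$d_t\ge2$. Since $f_0\le\Delta/K$ and $f_r\ge2/K$, we get $b\le2g+2L$.

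Every non-golden iteration with $d_t<2$ multiplies $p_t(v)$ by $K$. There are at most as
many of these as there are iterations that divide it by $K$, which is at most $g+b$. So
$r\le2(g+b)\le6g+4L$. It follows that if $v$ survives
$\lceil4L\rceil+6\lceil32K^2\ln(1/\eps)\rceil$ iterations, then it has survived at least
$32K^2\ln(1/\eps)$ golden ones. This has probability at most $\eps$.
\end{proof}

\end{document}
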